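\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem*{CorollaryA1}{Corollary A.1}
\newtheorem*{CorollaryA2}{Corollary A.2}
\newtheorem*{CorollaryC1}{Corollary C.1}
\numberwithin{equation}{section}

\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\l{\lambda}
\def\e{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\I{\mathbf I}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\cL{\mathcal L}
\def\cV{\mathcal V}
\def\cY{\mathcal Y}
\def\cZ{\mathcal Z}
\def\loc{{\rm loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

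\title{Unstable Entropy and the Kaplan--Yorke Formula on Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the unstable metric entropy of every ergodic measure of a toral automorphism in terms of the entropies of algebraic factors. In the totally irreducible case it is the amount by which the entropy exceeds the sum of the positive center exponents, or zero if there is no excess. If the automorphism is also hyperbolic, it follows that the dimension of every ergodic measure and of every closed invariant set is an explicit function of its entropy. We prove the same entropy formula for all H\"older equilibrium states of every $C^\infty$ partially hyperbolic Anosov diffeomorphism of the three-torus. In particular, every such diffeomorphism satisfies the Kaplan--Yorke formula, with no genericity assumption.
\end{abstract}

\maketitle

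\section{Introduction}

A partially hyperbolic diffeomorphism can produce entropy along its unstable leaves and along the expanding part of its center. The \emph{unstable metric entropy} $h^u_\mu(f)$ of Hu, Hua and Wu \cite{HHW} isolates the first contribution. For an ergodic measure, \cite[Corollary A.1]{HHW} gives
\begin{equation}\label{fineq}
h^u_\mu(f)\ \ge\ \max\Big\{0,\ h_\mu(f)-\sum_{\l_i^c>0}\l_i^cm_i\Big\},
\end{equation}
where $\l^c_i$ are the center Lyapunov exponents and $m_i$ their multiplicities. The theory of Ledrappier and Young \cite{LY2} expresses the defect in \eqref{fineq} through transverse dimensions, but it does not evaluate them.

Equality in \eqref{fineq} says that entropy fills the slow directions before it enters the fast ones. Applied at every gap of the Lyapunov spectrum, equality gives the dimension formula conjectured by Kaplan and Yorke for typical attractors \cite{FKYY}. It fails for products of a slow system and a fast one. The purpose of this paper is to show, for two classical families on tori, that nothing other than such an algebraic splitting can make it fail.

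For \emph{toral automorphisms} we determine $h^u_\mu$ for every ergodic measure, in every dimension and for every center (Theorem~A). When the automorphism is totally irreducible, equality always holds in \eqref{fineq}. This is a restriction on all invariant measures of a single automorphism, although these measures are as numerous as those of a shift. It yields a nonconformal counterpart of Furstenberg's formula for the dimension of closed $\times p$ invariant sets \cite{Fu} (Corollary~A.2). For diagonal integer matrices, by contrast, dimension is not determined by entropy \cite{KP}.

For \emph{nonlinear} maps with one-dimensional center, we show that strict inequality in \eqref{fineq} forces the stable and unstable foliations to be jointly integrable to infinite order along the measure (Theorem~B). On the three-torus we remove this alternative for equilibrium states, by reducing it to Theorem~A. The result is Theorem~C, which gives the Kaplan--Yorke formula for every smooth partially hyperbolic Anosov diffeomorphism of $\T^3$. We do not know whether the nonlinear statement extends to higher dimensional tori.

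The closest earlier results are in fractal geometry. Hochman \cite{Ho} computed the dimension of exponentially separated self-similar measures on the line, and Jordan and Rapaport \cite{JR} extended this to projections of ergodic measures. Their results are close to the irreducible case of Theorem~A when there is just one slow expanding direction. Rapaport \cite{Ra2} treated diagonal self-affine Bernoulli measures in higher dimensions. An arithmetic inequality between partial entropies of toral automorphisms is a key step in the work of Einsiedler and Lindenstrauss \cite{EL}. Theorem~C is in the spirit of the dichotomy of Ren and Shen \cite{RS} for analytic Weierstrass functions. For Gibbs $u$-states, alternatives like that of Theorem~B were obtained by the factorization method \cite{Ka,EPZ,ALOS,BEFRH}. Theorem~B makes no assumption on the conditional measures.

Our proofs use neither that method nor an inverse theorem for entropy. We look at the measure across a long piece of unstable leaf, in a randomly placed window of fixed size in the center. As the piece grows, what is seen converges by the reverse martingale theorem. If the limit is uniform, the center carries as much entropy as it can. Otherwise the limit defines a \emph{factor that is constant along unstable leaves}, and we draw our conclusions from its entropy.

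This construction is a form of the Mackey range of a cocycle. It is related to the scaling limits of \cite{BKPW} and to the quotient leafwise measures of \cite{Ka}. The passage from a real subspace to rational ones in Lemma~\ref{Lrational} is akin to an argument of Rapaport \cite{Ra1}. The function $T$ in Section~\ref{Storus} is a template in the sense of Tsujii and Zhang \cite{TZ,EPZ}.

Section~\ref{Sdef} contains the definitions and statements. Theorem~A is proved in Section~\ref{Slinear}. Section~\ref{Sfactor} constructs the factor for nonlinear maps. Theorems~B and~C are proved in Sections~\ref{Sflat} and~\ref{Storus}.

\section{Definitions and statements of main results}\label{Sdef}

Throughout, $f$ is a $C^\infty$ partially hyperbolic diffeomorphism of a closed manifold $M$, with splitting $TM=E^s\oplus E^c\oplus E^u$, and $\mu$ is an ergodic invariant probability measure. The ball of radius $\rho$ in the leaf $W^u(x)$ is $W^u_\rho(x)$, and $W^u_\loc(x)$ is a ball of fixed small radius. The same notation is used for $W^s$.

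We write $\a_m^n=\bigvee_{i=m}^nf^{-i}\a$. We identify measurable partitions and random variables with the $\sigma$-algebras they generate, and denote conditional mutual information by $\I(\cdot\,;\cdot\,|\,\cdot)$. Conditional measures on a partition $\xi$ are written $\mu^\xi_x$.

A partition is \emph{subordinate} to a foliation if almost every atom is a bounded subset of a leaf and contains a neighborhood of the given point in that leaf. By \cite[Theorem A]{HHW},
\[
h^u_\mu(f)=H_\mu(f^{-1}\xi|\xi)
\]
for every increasing generator $\xi$ subordinate to $W^u$. The conditional measures on the partitions $f^n\xi$ fit together, up to scalars, into a measure on $W^u(x)$. We denote its support by $K^u_x$, and define $K^s_x\subset W^s(x)$ in the same way.

\begin{definition}
The measure $\mu$ satisfies the \emph{entropy formula} if equality holds in \eqref{fineq}.
\end{definition}

Let $f$ be the automorphism of $\T^d$ given by $A\in{\rm GL}_d(\Z)$, and let $\tau\ge1$. Let $E^u$ be the sum of the generalized eigenspaces for eigenvalues of modulus greater than $\tau$. Let $E^w$ be the sum of those with modulus in $(1,\tau]$, which is the expanding part of the center. We use the same letter for a subtorus and for its tangent space. For an invariant subtorus $B$, let $f_B$ be the quotient automorphism of $\T^d/B$, let $h_\mu(f_B)$ be its entropy for the image of $\mu$, and put
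\[
\Lambda(B)=\log\big|\det A|_{E^w\cap B}\big|.
\]

A coset of $B$ meets an unstable leaf in at most one translate of $E^u\cap B$, because a lattice vector of the quotient cannot tend to zero under $A^{-n}$. Let $B_\mu$ be the smallest invariant subtorus such that $K^u_x\subset x+B_\mu$ for almost every $x$.

\begin{TheoremA}
Suppose that no quotient of two distinct eigenvalues of $A$ is a root of unity. Then for every $\tau\ge1$ and every ergodic measure $\mu$,
\[
h^u_\mu(f)=\max_B\big\{h_\mu(f)-h_\mu(f_B)-\Lambda(B)\big\},
\]
where $B$ ranges over all invariant subtori, including $0$ and $\T^d$. The maximum is attained at $B=B_\mu$.
\end{TheoremA}

Every automorphism has a power that satisfies the hypothesis. We call $A$ \emph{totally irreducible} if all its positive powers have irreducible characteristic polynomial. Let $0<\l_1\le\dots\le\l_k$ be the positive exponents of $A$, listed with multiplicity, and set
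\[
D^+(h)=\min_{1\le p\le k}\Big\{p-1+\frac{h-\l_1-\dots-\l_{p-1}}{\l_p}\Big\}.
\]
Define $D^-$ in the same way from $A^{-1}$.

\begin{CorollaryA1}
If $A$ is totally irreducible, then every ergodic measure satisfies the entropy formula for every $\tau$. If $A$ is also hyperbolic, then the pointwise dimension of every ergodic measure is
\[
\dim\mu=D^+(h_\mu(f))+D^-(h_\mu(f)).
\]
\end{CorollaryA1}

\begin{CorollaryA2}
Let $A$ be hyperbolic and totally irreducible. If a nonempty closed invariant set has topological entropy $h$, then its Hausdorff and box dimensions both equal $D^+(h)+D^-(h)$.
\end{CorollaryA2}

We turn to nonlinear maps. For $x'\in W^u_\rho(x)$ and $y\in W^s_\rho(x)$, the number
\[
\Delta(x',y)=\dist\big(W^s_\loc(x'),W^u_\loc(y)\big)
\]
measures the failure of a quadrilateral to close. Let $\Delta_x(\rho)$ be its supremum over $x'\in K^u_x\cap W^u_\rho(x)$ and $y\in K^s_x\cap W^s_\rho(x)$.

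\begin{definition}
The measure $\mu$ is \emph{jointly integrable to infinite order} if, for every $K>0$, we have $\mu\{x:\Delta_x(\rho)>\rho^K\}\to0$ as $\rho\to0$.
\end{definition}

\begin{TheoremB}
Suppose $\dim E^c=1$. Every ergodic measure either satisfies the entropy formula or is jointly integrable to infinite order.
\end{TheoremB}

\begin{TheoremC}
Let $f$ be a $C^\infty$ Anosov diffeomorphism of $\T^3$ which is partially hyperbolic with three one-dimensional bundles. Let $\mu$ be an ergodic measure with $K^s_x=W^s(x)$ almost everywhere. Then $\mu$ satisfies the entropy formula.
\end{TheoremC}

Equilibrium states of H\"older potentials have full support and local product structure \cite{Bo}, so Theorem~C applies to all of them.

\begin{CorollaryC1}
Let $f$ be as in Theorem~C, and let $\chi_1>\chi_2>\chi_3$ be the Lyapunov exponents of its SRB measure. The dimension of that measure is given by the Kaplan--Yorke formula:
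\[
\dim\mu_{\rm SRB}=
\begin{cases}
1+\chi_1/|\chi_2|&\text{if }\chi_1+\chi_2<0,\\
2+(\chi_1+\chi_2)/|\chi_3|&\text{if }\chi_1+\chi_2\ge0.
\end{cases}
\]
\end{CorollaryC1}

\section{Toral automorphisms}\label{Slinear}

Let $\mathbf K$ be the closure of the group generated by the elliptic part of $A$ in its real Jordan decomposition. In proving Theorem~A we may assume that $\mathbf K$ is connected. Indeed, this holds for a power of $A$, and by hypothesis the power has the same invariant subspaces as $A$. The ergodic components of $\mu$ for the power are permuted by $f$ and are saturated by unstable leaves modulo null sets. Passing to one of them multiplies all terms in the theorem by the same number and does not change $B_\mu$.

\subsection{Coding}

Let $B$ be an invariant subtorus of dimension $q$, and identify its lattice with $\Z^q$. Write the group $\T^d$ as $B\times(\T^d/B)$, and let $\cY$ be the invariant $\sigma$-algebra of the second factor. Lift the first coordinate of $x$ to a point $u(x)$ in a translate of the unit cube of $\R^q$. Then
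\begin{equation}\label{fcode}
u\circ f=Au+\phi-\kappa,
\end{equation}
where $\phi$ is bounded and $\cY$-measurable, and $\kappa$ takes finitely many values in $\Z^q$.

Let $\a$ be the partition according to the value of $\kappa$. Put $E=E^w\cap B$ and let $\pi:B\to E$ be the spectral projection. Let $N$ be the neutral component of $u$, that is, the component for the eigenvalues of modulus one. Set
\[
\zeta=\cY\vee\a_{-\infty}^{-1},\qquad X=\pi u,\qquad \xi=\zeta\vee X.
\]
By \eqref{fcode}, $f^{-1}\zeta=\zeta\vee\a$ and $f^{-1}\xi=\xi\vee\a$. Moreover, $\zeta$ determines the contracting component of $u$, and $\cY\vee\a_0^\infty$ determines the expanding component.

For almost every position of the cube, the Borel--Cantelli lemma shows that $\xi\vee N$ is subordinate to the foliation by translates of $E^u\cap B$. It is an increasing generator. Another such partition is obtained by joining $\cY$ to an increasing generator subordinate to $W^u$. The entropy does not depend on the choice \cite[Lemma 3.1.2]{LY1}, so
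\begin{equation}\label{fsub}
H(\a|\xi\vee N)\le h^u_\mu(f),\qquad\text{with equality if }B=B_\mu.
\end{equation}

\begin{lemma}\label{Lcode}
We have
\[
H(\a|\zeta)=h_\mu(f)-h_\mu(f_B),\qquad H(\a|\xi\vee N)=H(\a|\xi),\qquad \I(\a;X|\zeta)\le\Lambda(B).
\]
\end{lemma}

\begin{proof}
Let $(Z,\cA)$ be either $(X,\zeta)$ or $(N,\xi)$, and put $\ell=\Lambda(B)$ or $\ell=0$ respectively. Take a finite partition $\b$ of the range of $Z$ with null boundary, and let $\d>0$. This range has a partition $\b_n$ into $e^{n\ell+o(n)}$ sets whose images under $A^j$, $0\le j<n$, have diameter less than $\d$.

By \eqref{fcode}, $Z\circ f^j-A^jZ$ is $f^{-j}\cA$-measurable. Fano's inequality therefore gives
\[
H\big(\b(Z\circ f^j)\,\big|\,f^{-j}\cA\vee\b_n(Z)\big)\le\e(\d),
\]
where $\e(\d)\to0$ as $\d\to0$. By invariance and the chain rule,
\[
n\,\I(\a;\b(Z)|\cA)\le\sum_{j<n}\I\big(f^{-j}\a;\b_n(Z)\,\big|\,f^{-j}\cA\big)+n\e(\d)
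\le n\ell+n\e(\d)+o(n).
\]
Thus $\I(\a;Z|\cA)\le\ell$, which proves the last two assertions.

The factor $\cY\vee\a_{-\infty}^\infty$ determines $x$ apart from $N$. Given this factor, $e^{o(n)}$ cells suffice to locate $n$ iterates of $x$ to within $\d$. So the relative entropy over it is zero, and the first assertion is the Abramov--Rokhlin formula.
\end{proof}

\subsection{A factor constant along unstable leaves}

\begin{lemma}\label{Lfactor}
There are an invariant $\sigma$-algebra $\cZ$ with $\cY\subset\cZ\subset\xi$ and a $\cZ$-measurable family of linear subspaces $V_x\subset E$ with $V_{fx}=AV_x$, such that:
\begin{enumerate}
\item[(i)] the class of $X(x)$ modulo $V_x$ is $\zeta\vee\cZ$-measurable;
\item[(ii)] if $V_x=E$ almost everywhere, then $\I(\a;X|\zeta)=\Lambda(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\T^d\times E$, with the product of $\mu$ and Lebesgue measure, define
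\[
\Xi_n(x,a)=\big(\zeta(f^{-n}x),\ X(f^{-n}x)-A^{-n}a\big).
\]
By \eqref{fcode}, $\Xi_{n+1}$ is a function of $\Xi_n$. The map $(x,a)\mapsto(fx,Aa)$ shifts this sequence, so it preserves the tail $\sigma$-algebra $\cF=\bigcap_n\sigma(\Xi_n)$. Choose a bounded function $G$ that generates $\cF$ modulo null sets, and put
\[
\Theta(x)=G(x,\cdot)\in L^1_\loc(E).
\]
The functions $G(fx,Aa)$ and $G(x,a)$ are Borel functions of each other. Hence $\cZ=\cY\vee\sigma(\Theta)$ is invariant, and the closed group $V_x$ of periods of $\Theta(x)$ satisfies $V_{fx}=AV_x$.

Let $V_x^0$ be the identity component of $V_x$. If $V_x\ne V_x^0$, then the distance from $V_x\setminus V^0_x$ to $V^0_x$ is positive and finite. It tends to infinity along the orbit, because $A$ expands $E$. This contradicts recurrence, so $V_x$ is a subspace.

Since $G$ is a function of $\Xi_0$, it has the form $\tilde G(\zeta(x),X(x)-a)$. Thus $\cZ\subset\xi$. Also, if two typical points $x,x'$ in one atom of $\zeta$ have the same $\Theta$, then $X(x)-X(x')\in V_x$. This proves (i).

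Suppose now that $V_x=E$, so that $G$ depends only on $x$. Choose coordinates on $E$, write $\lfloor\cdot\rfloor$ for the integer part of a vector, and let $a$ be uniform in the unit cube and independent of $x$. Then $a$ is independent of $\cF$. By the reverse martingale theorem and the invariance of $\mu$, for each $L\ge1$,
\begin{equation}\label{fmart}
\lim_{n\to\infty}H\big(\lfloor A^La\rfloor\,\big|\,\zeta,\ A^nX-a\big)=H(\lfloor A^La\rfloor)\ge L\Lambda(B).
\end{equation}

Put $\eta(n)=H(\lfloor A^nX\rfloor\,|\,\zeta)$. For a given $n$, realize $a$ as the fractional part of $A^nX+w$, where $w$ is uniform in the cube and independent of $x$. Knowing $A^nX-a$ is the same as knowing $w$ and $\lfloor A^nX+w\rfloor$. Given $w$ and $\lfloor A^{n+L}X\rfloor$, the pair $(\lfloor A^nX+w\rfloor,\lfloor A^La\rfloor)$ takes a number of values bounded independently of $n$ and $L$. The chain rule and \eqref{fmart} give
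\[
\liminf_{n\to\infty}\big(\eta(n+L)-\eta(n)\big)\ge L\Lambda(B)-C
\]
with $C$ independent of $L$. Hence $\liminf\eta(n)/n\ge\Lambda(B)$. On the other hand,
\[
\eta(n)\le\I(\a_0^{n-1};X|\zeta)+H\big(\lfloor A^nX\rfloor\,\big|\,f^{-n}\zeta\big)=n\,\I(\a;X|\zeta)+O(1).
\]
Together with Lemma~\ref{Lcode}, this proves (ii).
\end{proof}

\begin{lemma}\label{Lrational}
If $V_x\ne E$ almost everywhere, then there is an invariant subtorus $B'\subsetneq B$ such that the factor $\T^d/B'$ has zero entropy relative to $\cZ$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $Z_L$ be the cube of side $e^{-L}$ that contains the orthogonal projection of $X(x)$ to $V_x^\perp$. It is $\zeta\vee\cZ$-measurable. By \eqref{fcode}, there is an integer $C$ such that $\cZ\vee\a_0^{CL}$ determines $Z_L$ up to boundedly many choices. Since
\[
\I(\zeta;\a_0^{n-1}|\cZ)=H(\a_0^{n-1}|\cZ)-nH(\a|\a_{-\infty}^{-1}\vee\cZ)=o(n),
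\]
we obtain
\begin{equation}\label{fsmall}
H(Z_L|\cZ)\le\I(\zeta;\a_0^{CL}|\cZ)+O(1)=o(L).
\end{equation}

\emph{Step 2.} A recurrent point of $A$ on a Grassmannian is fixed by the hyperbolic and unipotent parts of $A$. By ergodicity, $V_x$ is therefore distributed as $gV_0$, where $V_0$ is a fixed subspace and $g$ is uniform in the torus $\mathbf K$. The subspace $V^*=\bigcap_g gV_0$ is $A$-invariant and different from $E$.

For $v\in E$, the function $g\mapsto\dist(g^{-1}v,V_0)^2$ is a trigonometric polynomial of bounded degree. Its maximum is comparable to $\dist(v,V^*)^2$, since the square roots of both quantities are norms on $E/V^*$. The Remez inequality gives $C,c>0$ such that
\begin{equation}\label{fremez}
\mu\{x:\dist(v,V_x)\le\e\dist(v,V^*)\}\le C\e^c\qquad(v\notin V^*,\ \e>0).
\end{equation}

Iterating \eqref{fcode}, write $u\circ f^n=A^nu+\phi_n-\kappa_n$. Fix $C_1>\log\|A\|$ with $|\kappa_n|\le e^{C_1n}$ for large $n$, and put
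\[
\mathcal N_n=\big\{k\in\Z^q:\ |k|\le2e^{C_1n},\ \dist(\pi k,V^*)\le e^{-qC_1n}\big\}.
\]
Summing \eqref{fremez} over $k$, we find $C_2$ with the following property. Outside a $\cZ$-measurable set of measure $o(1)$, every $k\in\Z^q$ with $|k|\le2e^{C_1n}$ and $\dist(\pi k,V_{f^nx})\le e^{-C_2n}$ belongs to $\mathcal N_n$.

Let $B_n$ be the smallest invariant subtorus whose tangent space contains $\mathcal N_n$. Fix an integer $C_3>C_1+C_2$ and take $L=C_3n$. We have
\[
\pi\kappa_n=A^nX-X\circ f^n+\pi\phi_n.
\]
So for large $n$, if two points of one atom of $\cZ$ have the same $Z_L$ and $Z_L\circ f^n$, their values of $\pi\kappa_n$ agree modulo $V_{f^nx}$ to within $e^{-C_2n}$. Outside the exceptional set, their values of $\kappa_n$ then agree modulo $B_n$. As $\kappa_n$ takes $e^{O(n)}$ values, \eqref{fsmall} yields
\[
H(\kappa_n\bmod B_n\,|\,\cZ)=o(n).
\]

The sequence $(\kappa_n\circ f^{jn}\bmod B_n)_{j\in\Z}$, together with $\cY$, determines $x\bmod B_n$ apart from a bounded neutral component. As in Lemma~\ref{Lcode}, that component carries no entropy. Hence the entropy of $\T^d/B_n$ relative to $\cZ$ is at most $\frac1nH(\kappa_n\bmod B_n|\cZ)$, which tends to zero.

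\emph{Step 3.} The subspaces $\bigcap_{n\ge m}B_n$ increase with $m$, so they are eventually equal to some invariant rational subspace $B'$. For every large $m$, $B'$ is the intersection of at most $q$ of the subspaces $B_n$ with $n\ge m$. The map from $\T^d/B'$ to the product of the corresponding quotients has finite kernel. By subadditivity and Step~2, $\T^d/B'$ has zero entropy relative to $\cZ$.

It remains to show that $B'\ne B$. The space $B_n$ has a basis of vectors $A^ik$ with $k\in\mathcal N_n$ and $0\le i<q$. By Cramer's rule, a fixed integer vector $k'\in B'$ has coefficients $O(e^{(q-1)C_1n})$ in this basis. Since $V^*$ is invariant, $\dist(\pi k',V^*)=O(e^{-C_1n})$. Letting $n\to\infty$ gives $\pi B'\subset V^*\ne E$.
\end{proof}

\subsection{Proof of Theorem A and its corollaries}

\begin{proof}[Proof of Theorem A]
For every $B$, \eqref{fsub} and Lemma~\ref{Lcode} give
\[
h^u_\mu(f)\ge H(\a|\zeta)-\I(\a;X|\zeta)\ge h_\mu(f)-h_\mu(f_B)-\Lambda(B).
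\]
Take $B=B_\mu$. The first inequality is then an equality, and so is the second if $V_x=E$.

Otherwise, take $B'$ from Lemma~\ref{Lrational}. We use the Rokhlin--Sinai theorem \cite[\S12]{Ro} in its relative form: an increasing generating $\sigma$-algebra that contains an invariant $\sigma$-algebra $\cZ$ contains every factor of zero entropy relative to $\cZ$. Applied to $\xi\vee N$, it shows that $x\bmod B'$ is almost surely constant on the atoms of $\xi\vee N$. By invariance, the same holds on the atoms of all the partitions $f^n(\xi\vee N)$. Thus $K^u_x\subset x+B'$ almost everywhere, contrary to the minimality of $B_\mu$.
\end{proof}

\begin{proof}[Proof of Corollary A.1]
The powers of $A$ have distinct eigenvalues, so Theorem~A applies. The only invariant subtori are $0$ and $\T^d$, and they give the two terms in \eqref{fineq}.

By \cite{LY2}, the dimension of $\mu$ along the full unstable leaves is a sum over the distinct positive exponents. The term for an exponent is the difference of the two adjacent partial entropies, divided by that exponent. With the entropy formula at every $\tau$, the sum is $D^+(h_\mu(f))$. The same applies to $A^{-1}$. For a hyperbolic measure, the pointwise dimension is the sum of the stable and unstable dimensions \cite{BPS}.
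\end{proof}

\begin{proof}[Proof of Corollary A.2]
By expansiveness, the set carries an ergodic measure of entropy $h$. Corollary~A.1 gives the lower bound for its Hausdorff dimension.

The set is covered by $e^{(n+m)(h+o(1))}$ Bowen balls for the time interval $[-m,n]$. These are contained in boxes whose unstable sides are $O(e^{-n\l_j})$, and similarly for the stable sides. Given $\rho>0$ and $p$, choose $n$ with $e^{-n\l_p}\asymp\rho$. Cutting a box into pieces of unstable diameter $\rho$ costs a factor $O\big(\prod_{j<p}e^{n(\l_p-\l_j)}\big)$. Together with $e^{nh}$, this is $O(\rho^{-D^+(h)})$ for the best $p$. Choosing $m$ in the same way for $A^{-1}$ bounds the upper box dimension by $D^+(h)+D^-(h)$.
\end{proof}

\section{One-dimensional center}\label{Sfactor}

In this section and the next, $\dim E^c=1$ and $\mu$ does not satisfy the entropy formula. Write $h=h_\mu(f)$ and $h^u=h^u_\mu(f)$, and let $\l$ be the center exponent. Since $h^u\le h$, we have
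\begin{equation}\label{fdrop}
\l>0,\qquad h^u>0,\qquad h<h^u+\l.
\end{equation}

We may assume that $E^c$ has an orientation preserved by $f$. For this, lift $f$ to the orientation cover of $E^c$ and choose an ergodic lift of $\mu$. Entropies are unchanged. So are the leafwise supports, because ergodic components are saturated by stable and unstable leaves modulo null sets. We use an adapted metric and put $J=\|Df|_{E^c}\|$ and $J_n=\|Df^n|_{E^c}\|$.

\subsection{A center coordinate}

\begin{lemma}\label{Lcoord}
There are a finite generator $\a$ and measurable functions $X:M\to[0,1]$, $r\ge0$ and $b$ with the following properties, where $\zeta=\a_{-\infty}^{-1}$.
\begin{enumerate}
\item[(i)] For almost every $x$ and all $y\in\a_0^n(x)$, we have $\dist(y,W^s_\loc(x))\le C(x)e^{-n\l/2}$. The partition $\a_0^\infty$ is subordinate to $W^s$, with atoms in local leaves.
\item[(ii)] $X\circ f=e^rX+b$, where $r$ and $b$ are $f^{-1}\zeta$-measurable and $\int r\,d\mu=\l$.
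\item[(iii)] The partition $\xi=\zeta\vee X$ is subordinate to $W^u$, with atoms in local leaves.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma\in(0,1]$ be a H\"older exponent of the splitting, and put $\e=\gamma\l/10$. Choose $\a$ of small diameter such that the $\d$-neighborhood of $\partial\a$ has measure $O(\d)$.

For nearby points write $v(x,y)=\exp_x^{-1}y=v^s+v^c+v^u$. We use the maximum norm and regard $v^c$ as a real number. Then $v(fx,fy)=Df\,v(x,y)+O(|v|^2)$. Consider the cone
\[
\mathcal C=\{|v^s|\le\max(|v^c|,|v^u|)\}.
\]
As long as two orbits stay close, a displacement in $\mathcal C$ stays in $\mathcal C$ and grows by at least the factor $e^{-\e}J$. A displacement outside $\mathcal C$ grows uniformly under $f^{-1}$.

If $y\in\a_0^n(x)$, choose $z\in W^s_\loc(x)$ with $v(z,y)\in\mathcal C$. The orbits of $y$ and $z$ stay close up to time $n$, which gives the estimate in (i). If $y\in\zeta(x)$, then $v_n=v(f^{-n}x,f^{-n}y)\in\mathcal C$ for all $n\ge0$, and so
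\[
|v_n|\le C(x)e^{-(\l-2\e)n}.
\]
A point with the same full itinerary as $x$ would have a displacement in $\mathcal C$ that stays bounded in forward time, so $\a$ is a generator. By the Borel--Cantelli lemma, $\a_0^\infty(x)$ contains a neighborhood of $x$ in $W^s(x)$. Likewise $\zeta(x)$ contains a neighborhood of $x$ in its Pesin unstable manifold, which has dimension $\dim E^u+1$.

For $y\in\zeta(x)$ define
\[
\pi_x(y)=\lim_{n\to\infty}J_n(f^{-n}x)\,v_n^c.
\]
Successive terms differ by $O(J_n(f^{-n}x)|v_{n+1}|^2)$, so the limit exists uniformly on $\zeta(x)$. The center displacements between three points at mutual distance at most $\d$ are additive up to $O(\d^{1+\gamma})$. Hence, for $x'\in\zeta(x)$,
\[
\pi_x=\pi_x(x')+\ell\,\pi_{x'},\qquad \ell=\prod_{n\ge1}\frac{J(f^{-n}x)}{J(f^{-n}x')}>0.
\]

If $y\in W^u(x)$, then $\pi_x(y)=0$ by domination. If $y\notin W^u_\loc(x)$, the cone characterization of strong unstable plaques \cite{HPS} shows that $v_n$ eventually lies outside the cone $\{|v^u|\ge\max(|v^s|,|v^c|)\}$. Then $|v_n|=|v_n^c|$. Successive terms in the limit now have ratio $1+O(|v_n|)$, so $\pi_x(y)\ne0$. Thus the level sets of $\pi_x$ are the unstable plaques in $\zeta(x)$. In particular, $\pi_x$ is not constant.

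Let $\varphi_x$ be the increasing affine function of $\pi_x$ with infimum $0$ and supremum $1$ on $\zeta(x)$. It depends only on the atom. Put $X(x)=\varphi_x(x)$, which gives (iii). On $(f^{-1}\zeta)(x)\subset\zeta(x)$ we have $\pi_{fx}\circ f=J(x)\pi_x$. Therefore $\varphi_{fx}\circ f=e^r\varphi_x+b$ there, with $r\ge0$ and $b$ depending only on this smaller atom. The nonnegative function $r$ is measurably cohomologous to $\log J$, so its integral is $\l$ \cite[Proposition 2.2]{LS}.
\end{proof}

We have $f^{-1}\xi=\xi\vee\a$, and hence
\begin{equation}\label{fent}
H(\a_0^{n-1}|\zeta)=nh,\qquad H(\a_0^{n-1}|\xi)=nh^u.
\end{equation}
We write $r_n=\sum_{j<n}r\circ f^j$.

\subsection{The factor}

The center derivative is no longer constant, so the factor now depends on a scale parameter $t$.

\begin{lemma}\label{Ltheta}
There is a measurable map $\Theta$ from $M\times\R$ to a standard Borel space such that, modulo null sets,
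\[
\Theta(fx,t-r(x))=\Theta(x,t)\qquad\text{and}\qquad\zeta\vee t\vee\Theta=\xi\vee t.
\]
\end{lemma}

\begin{proof}
The map $\Phi(x,t,a)=(fx,t-r(x),a)$ preserves $\mu\times dt\times da$ on $M\times\R\times\R$. For each $T$ it has the fundamental domain
\[
D_T=\{T-r(f^{-1}x)\le t<T\}.
\]
Put $\Xi=(\zeta(x),\,t,\,X(x)-e^{-t}a)$, and let $\Xi_T$ be the value of $\Xi$ at the point where the $\Phi$-orbit meets $D_T$.

By Lemma~\ref{Lcoord}(ii), $\Xi\circ\Phi^{-1}$ is a function of $\Xi$. Membership in $D_T$ is also determined by $\Xi$. So the $\sigma$-algebras generated by $\Xi_T$ decrease as $T$ increases, and on $\{t<T\}$ the variable $\Xi_T$ is a function of $\Xi$. Let $G$ be a bounded function that generates their intersection. It is $\Phi$-invariant and is a function of $\Xi$.

We claim that $G$ depends on $a$. Suppose not. On the quotient by $\Phi$, restrict $a$ to $[0,1)$ and normalize the measure, which is finite. The reverse martingale theorem gives
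\begin{equation}\label{fmart2}
H(\lfloor2a\rfloor\,|\,\Xi_T)\to\log2.
\end{equation}
Choose $\d>0$ such that the $\zeta$-measurable set $\Gamma=\{r\circ f^{-1}\ge\d\}$ has positive measure. Let $\mu_\Gamma$ be the normalized restriction of $\mu$. With $w$ uniform in $[0,1)$ and independent of $x$, put
\[
\psi(t)=H_{\mu_\Gamma}\big(\lfloor e^tX+w\rfloor\,\big|\,\zeta,w\big).
\]
Realizing $a$ as the fractional part of $e^tX+w$ shows that
\[
\psi(t+\log2)-\psi(t)=H_{\mu_\Gamma}\big(\lfloor2a\rfloor\,\big|\,\zeta,\ e^tX-a\big).
\]
Since $D_T$ contains $\Gamma\times[T-\d,T)\times\R$, \eqref{fmart2} implies that the average of this increment over $[T-\d,T]$ tends to $\log2$. Integrating in $t$, we get
\[
\int_T^{T+\log2}\psi(t)\,dt\ge T\log2-o(T).
\]

On an atom of $f^{-n}\zeta$, the function $X$ lies in an interval of length $e^{-r_n}$. So for $n=\lfloor t/\l\rfloor$,
\[
\psi(t)\le\I_{\mu_\Gamma}(\a_0^{n-1};X|\zeta)+\int\log(2+e^{t-r_n})\,d\mu_\Gamma=n(h-h^u)+o(n).
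\]
The last step uses the $L^1$ ergodic theorem, since the information functions of $\a_0^{n-1}$ given $\zeta$ and given $\xi$ are Birkhoff sums. The two estimates give $h-h^u\ge\l$, contrary to \eqref{fdrop}. This proves the claim.

Consequently there is $\d>0$ such that, for a set of $(x,s)$ of positive measure, $G(x,s,\cdot)$ has no period in $(0,\d)$. This set is invariant under $(x,s)\mapsto(fx,s-r(x))$. By ergodicity, for almost every $x$ its section has positive measure in every negative half-line. Define
\[
\Theta(x,t)=\big[(s,a)\mapsto G(x,t+s,a)\big]\in L^1_\loc(\R^2).
\]
It has the required invariance and is a function of $(\xi(x),t)$. Suppose that typical points $x,x'$ in one atom of $\zeta$ satisfy $\Theta(x,t)=\Theta(x',t)$. Then $e^s|X(x)-X(x')|$ is a period of $G(x,s,\cdot)$ for almost every $s$. Taking $s$ very negative gives $X(x)=X(x')$.
\end{proof}

\subsection{Two itineraries on one unstable leaf}

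\begin{proposition}\label{Ppair}
Choose $x$ with law $\mu$, and then $x'$ with law $\mu_x^\xi$. Then
\[
H\big(\a_0^{n-1}(x')\,\big|\,\a_0^{n-1}(x)\big)\le nh^u+o(n).
\]
\end{proposition}

\begin{proof}
Let $t$ be uniform in $[0,1)$ and independent of $(x,x')$. The circle extension $\bar f(x,t)=(fx,\,t-r(x)\bmod1)$ is isometric on fibers, so it has entropy $h$.

For a finite partition $\b$ of the target of $\Theta$, put $c_i=\b(\Theta(x,t+i))$. Given $\e>0$, Lemma~\ref{Ltheta} allows us to choose $\b$ so that
\[
H(\a|\zeta\vee t\vee c_0)\le h^u+\e.
\]
The integer $N_j=\lceil r_j-t\rceil$ is $f^{-j}\zeta\vee t$-measurable, and $c_i\circ\bar f^j=c_{i+N_j}$. Moreover $N_j/j\to\l$ in $L^1$. Consider the word $\mathbf c=(c_i)_{0\le i<\l n}$.

On the event $\{N_j<\l n\}$, the symbol $c_0\circ\bar f^j$ is determined by $f^{-j}\zeta\vee t\vee\mathbf c$. The probabilities of the complementary events, for $j<n$, have sum $o(n)$. By the chain rule,
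\[
H(\a_0^{n-1}|\zeta\vee t\vee\mathbf c)\le n(h^u+\e)+o(n).
\]
Comparing with \eqref{fent}, we obtain $H(\mathbf c)\ge n(h-h^u-\e)-o(n)$.

The word $(c_i)_{0\le i<N_1}$ has integrable length, and hence finite entropy. Its first $n$ iterates under $\bar f$ determine $\mathbf c$, apart from a final block of expected length $o(n)$. Since $\bar f$ has entropy $h$, it follows that $H(\a_0^{n-1}\vee\mathbf c)\le nh+o(n)$. As $H(\a_0^{n-1})\ge nh$, we conclude that
\[
H(\mathbf c|\a_0^{n-1})=o(n),\qquad H(\a_0^{n-1}|\mathbf c)\le n(h^u+\e)+o(n).
\]
The word $\mathbf c$ is the same for $(x,t)$ and $(x',t)$. Apply the first estimate to $x$ and the second to $x'$, add them, and let $\e\to0$.
\end{proof}

\section{Joint integrability}\label{Sflat}

\subsection{Finite-dimensional approximation}

Let $x'\in W^u_\rho(x)$ and $y\in W^s_\rho(x)$. In the exponential chart at $x$, the plaques $W^s_\loc(x')$ and $W^u_\loc(y)$ are uniformly $C^\infty$ graphs of small slope. Their projections to $E^s_x\oplus E^u_x$ cross at one point, at distance $O(\rho)$ from the origin. Let $g(x',y)$ be the difference of their center coordinates over that point. Then $|g|$ is uniformly comparable to $\Delta$.

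By an \emph{invariant family} we mean a measurable family of finite-dimensional spaces $\cV_x$ of continuous functions on $W^s(x)$ such that $\cV_{fx}\circ f=\cV_x$.

\begin{lemma}\label{Lapprox}
For every integer $K\ge1$ there is an invariant family with the following property. For almost every $x$, all $\rho<\rho(x)$ and all $x'\in W^u_\rho(x)$, there is $p\in\cV_x$ with
\[
|g(x',y)-p(y)|\le C(x)\rho^K\qquad\text{for all }y\in W^s_\rho(x).
\]
The same holds with the roles of the two foliations exchanged.
\end{lemma}

\begin{proof}
We use the normal form theorem of \cite{KS}. Let $F_x$ be a measurable family of local diffeomorphisms of $(\R^m,0)$ over an invertible ergodic system, uniformly bounded with their inverses in every $C^k$ norm. Suppose the derivative cocycle at $0$ has negative Lyapunov exponents. Then there are $C^\infty$ local coordinates $H_x$ in which the maps $P_x=H_{fx}\circ F_x\circ H_x^{-1}$ are invertible polynomial maps. All compositions $P^n_x$, $n\in\Z$, have uniformly bounded degree.

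The map $f$ acts on the bundle of $K$-jets of submanifolds of dimension $\dim E^u$. The jet $\mathsf j(y)$ of $W^u(y)$ at $y$ is an invariant section. It is H\"older, by the H\"older continuity of $W^u$ and interpolation with the uniform smoothness of its leaves.

Let $F_x$ be the restriction of this action to the jets based on $W^s(x)$, in a chart centered at $\mathsf j(x)$. Its derivative is block triangular. The diagonal blocks are $Df|_{E^s}$ and the actions on ${\rm Hom}({\rm Sym}^kE^u,TM/E^u)$ for $1\le k\le K$. All of them contract, so the theorem applies.

For $y\in W^s(x)$, the formula
\[
\Psi_x(y)=(P_x^n)^{-1}H_{f^nx}\big(\mathsf j(f^ny)\big),\qquad n\text{ large},
\]
extends $H_x\circ\mathsf j$ continuously to the whole leaf, and $\Psi_{fx}\circ f=P_x\circ\Psi_x$. Let $\cV_x$ be spanned by the functions $Q\circ P_x^n\circ\Psi_x$, where $n\in\Z$ and $Q$ is a polynomial of degree at most $D$. This is an invariant family.

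Replacing $W^u_\loc(y)$ by its Taylor polynomial of degree $K$ at $y$ changes $g(x',y)$ by $O(\rho^{K+1})$. By the implicit function theorem, the new value is a smooth function of $\mathsf j(y)$, with bounds uniform in $x'$. Expand this function to degree $D$ in the coordinates $H_x$. Since $\Psi_x$ is H\"older near $x$ and vanishes at $x$, the remainder is at most $C(x)\rho^K$ when $D$ is large.

The symmetric statement follows by considering $f^{-1}$.
\end{proof}

Put $\sigma_j=\a_{-j}^\infty$ and $\xi_m=f^{-m}\xi$.

\begin{lemma}\label{Lnorm}
Given an invariant family, for almost every $z$ there is $\d>0$ with the following property. If $S\subset\supp\mu_z^{\sigma_0}$ and the $\d$-neighborhood of $S$ has $\mu_z^{\sigma_0}$-measure greater than $1-\d$, then
\[
\sup_{\supp\mu_z^{\sigma_0}}|p|\le2\sup_S|p|\qquad\text{for all }p\in\cV_z.
\]
The same holds on unstable leaves, with $\xi$ in place of $\sigma_0$.
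\end{lemma}

\begin{proof}
As $\d\to0$, such sets become uniformly dense in the compact support. The unit ball of a finite-dimensional space of continuous functions on that support is equicontinuous.
\end{proof}

\subsection{Proof of Theorem B}

Fix an integer $K\ge2$, let $m\to\infty$, and put $n=Km$. Choose $x$ with law $\mu$ and then $x'$ with law $\mu_x^{\xi_m}$. Let $W=\a_m^{n-1}(x')$. By \eqref{fent}, $H(W|x)=(n-m)h^u$. By Proposition~\ref{Ppair}, $H(W|\sigma_0(x))\le(n-m)h^u+o(m)$. Hence
\[
\sum_{j\ge0}\I\big(W;\sigma_{j+1}(x)\,\big|\,\sigma_j(x)\big)=\I\big(W;x\,\big|\,\sigma_0(x)\big)=o(m).
\]
By the pigeonhole principle there are integers $L=L(m)\to\infty$ and $j=j(m)\in[m/2,m]$ such that
\begin{equation}\label{fwindow}
\I\big(W;\sigma_{j+L}(x)\,\big|\,\sigma_j(x)\big)\to0.
\end{equation}

Let $S$ be the set of $y\in\sigma_j(x)\cap\supp\mu_x^{\sigma_j}$ for which $W^u_\loc(y)$ contains a point $y'$ with
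\[
\a_0^{m-1}(y')=\a_0^{m-1}(y),\qquad\a_m^{n-1}(y')=W.
\]
This set depends only on $\sigma_j(x)$ and $W$. It contains $x$ almost surely, as we can take $y'=x'$.

Let $U$ be the union of the atoms of $\sigma_{j+L}$ that meet $S$. Given $\sigma_j(x)$ and $W$, the law of $\sigma_{j+L}(x)$ is carried by $U$. So the mutual information in \eqref{fwindow} is at least the expectation of $-\log\mu_x^{\sigma_j}(U)$. Thus $\mu_x^{\sigma_j}(U)\to1$ in probability.

The point $z=f^{-j}x$ has law $\mu$, and the diameters of the atoms of $\sigma_L$ tend to zero. Lemma~\ref{Lnorm} at $z$ shows that, with probability tending to one,
\begin{equation}\label{fnorm}
\sup_{\supp\mu_x^{\sigma_j}}|p|\le2\sup_S|p|\qquad\text{for all }p\in\cV_x.
\end{equation}

For $y\in S$, the points $y'$ and $x'$ have the same $\a_0^{n-1}$-itinerary. Lemma~\ref{Lcoord}(i) gives $\Delta(x',y)\le C(x')e^{-n\l/2}$. The diameters of $\xi_m(x)$ and $\sigma_j(x)$ are exponentially small in $m$. So Lemma~\ref{Lapprox} and \eqref{fnorm} give $c>0$, independent of $K$, such that with probability tending to one
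\begin{equation}\label{fhalf}
\sup\{|g(x',y)|:y\in\supp\mu_x^{\sigma_m}\}\le e^{-cKm}.
\end{equation}

Hence, outside a set of $x$ of measure $o(1)$, the points $x'$ that satisfy \eqref{fhalf} have $\mu_x^{\xi_m}$-measure $1-o(1)$. Apply the unstable versions of Lemma~\ref{Lapprox} at $x$ and of Lemma~\ref{Lnorm} at $f^mx$. After decreasing $c$, still independently of $K$, we obtain \eqref{fhalf} for all $x'\in\supp\mu_x^{\xi_m}$.

Finally, take $C$ larger than $\log\|Df^{\pm1}\|$ and put $\rho=e^{-Cm}$. With probability tending to one, $W^u_\rho(x)\subset\xi_m(x)$ and $W^s_\rho(x)\subset\sigma_m(x)$. Then $\Delta_x(\rho)=O(\rho^{cK/C})$. Since $K$ is arbitrary and $\Delta_x$ is monotone, $\mu$ is jointly integrable to infinite order. \qed

\section{The three-torus}\label{Storus}

Let $f$ and $\mu$ be as in Theorem~C, and suppose that the entropy formula fails. By \eqref{fdrop}, the center is uniformly expanding and $h^u_\mu(f)>0$. By Theorem~B, $\mu$ is jointly integrable to infinite order. We will show that $W^s$ and $W^u$ are jointly integrable everywhere.

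This conclusion is local and does not change under iteration. So in the next two subsections we may assume that the line bundles are oriented and that the flat metric is adapted.

\subsection{Smoothness along stable leaves}

We call an object \emph{$s$-smooth} if it is $C^\infty$ along stable leaves, with uniform bounds. Let $\omega^u$ be the unit covector that annihilates $E^s\oplus E^c$. It is $s$-smooth by the $C^r$ section theorem \cite{HPS}, since $f^{-1}$ expands the stable leaves. Let $\omega^\perp$ be the unit covector that annihilates $E^s$ and is orthogonal to $\omega^u$. Then
\[
f^*\omega^u=a^u\omega^u,\qquad f^*\omega^\perp=a^c\omega^\perp+b\,\omega^u,
\]
with $s$-smooth coefficients. The plane $E^s\oplus E^u$ is the kernel of $\omega=\omega^\perp+T\omega^u$, for a continuous function $T$. We have $f^*\omega=a^c\omega$, and hence $T=\cL T$, where
\[
\cL P=\frac{a^u}{a^c}\,P\circ f+\frac b{a^c}.
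\]

For $x'\in W^u(x)$ close to $x$, describe the local stable leaf of $x'$ as $\{y+V(y)\}$, where $y$ runs over $W^s_\loc(x)$ and $V(y)\perp E^s_y$. The field $V$ is uniformly $C^\infty$.

Fix a small $\d>0$. Suppose that $|V|\le v$ on a stable segment $I$ of length at least $v^\d$. The Landau--Kolmogorov inequalities give
\begin{equation}\label{finterp}
|V^{(j)}|\le C_{j,\d}\,v^{1-(j+1)\d}\quad\text{on }I.
\end{equation}
In particular, the tangent lines of the two leaves differ by $O(v^{1-2\d})$. So if $y\in I$ and $q\in W^s_\loc(x')$ satisfy $|q-y|=O(v)$, then
\begin{equation}\label{fchord}
q-y\in V(y)+E^s_y+O(v^{2-2\d}).
\end{equation}
Take for $q$ the point closest to $W^u_\loc(y)$. Since unstable leaves have bounded curvature, we get
\begin{equation}\label{fomega}
|\omega(V(y))|\le C\big(\Delta(x',y)+v^{2-2\d}\big).
\end{equation}

\begin{lemma}\label{Lsmooth}
The function $T$ is $s$-smooth.
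\end{lemma}

\begin{proof}
Fix a large $k$. We will take $\d$ small in terms of $k$. Let $R$ be large in terms of $\d$.

The unstable conditional measures have positive pointwise dimension \cite{LY2}. So for almost every $x$ and all small $\rho$, the set $K^u_x$ contains a point $x'$ with $\rho^{2R}\le d(x,x')\le\rho^R$. By Theorem~B and the hypothesis on $K^s_x$, for arbitrarily small $\rho$ we can choose $x$ and $x'$ so that also $\Delta(x',y)\le\rho^{5R}$ on all of $I=W^s_\rho(x)$.

Put $v=\sup_I|V|$. Then $v\ge c\rho^{2R}$, and $v\le\rho^{1/\d}$ by the H\"older continuity of $W^s$. By \eqref{fomega}, $\omega(V)=O(v^{2-2\d})$ on $I$. By \eqref{finterp}, $|V|\ge v/2$ on a subsegment $I'$ of length $cv^{2\d}$. It follows that $|\omega^u(V)|\ge cv$ on $I'$. The function $P=-\omega^\perp(V)/\omega^u(V)$ therefore satisfies
\[
\|P-T\|_{C^0(I')}\le Cv^{1-2\d},\qquad\|P\|_{C^k(I')}\le Cv^{-2k\d}.
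\]

Apply $\cL$ repeatedly, pulling the segment back by $f$ each time. One step multiplies $\|P-T\|_{C^0}$ and $\|P\|_{C^k}+1$ by at most a constant. After $O(\d\log(1/v))$ steps the segment has length at least one. On such segments,
\[
\|\cL P\|_{C^k}\le\tfrac12\|P\|_{C^k}+C_k(\|P\|_{C^0}+1).
\]
Indeed, the coefficient of $P^{(k)}\circ f$ in $(\cL P)^{(k)}$ is as small as we wish when $k$ is large, and the lower derivatives are bounded by interpolation.

After $O_k(\d\log(1/v))$ further steps, the $C^k$ norm is bounded by a constant depending only on $k$. If $\d$ is small enough, the distance to $T$ stays below $v^{1/2}$ throughout. As $\rho\to0$, the lengths of the final segments tend to infinity. They become dense, because $W^s$ is minimal. By the Arzel\`a--Ascoli theorem, $T$ is $C^{k-1}$ along every stable leaf, with uniform bounds.
\end{proof}

\subsection{Closing the quadrilaterals}

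\begin{lemma}\label{Lclose}
The foliations $W^s$ and $W^u$ are jointly integrable.
\end{lemma}

\begin{proof}
Fix small constants $\rho_0\gg\rho_1>0$. Call an unstable segment $[x,x']$ an \emph{$n$-piece} if its image under $f^n$ has length between $\rho_1/2$ and $\rho_1$. For $0\le i\le n$, let $V_i$ be the field on $W^s_{\rho_0}(f^ix)$ defined by $f^ix'$. Put
\[
v_i=\sup|V_i|,\qquad s=\sup|\omega(V_0)|.
\]
Then $v_n\asymp1$. By the H\"older continuity of $W^s$, $v_i\le C\theta^{n-i}$ for a fixed $\theta<1$.

\emph{Step 1: one piece.} On $W^s_{\rho_0}(x)$ define
\[
\omega_x(y)=\omega(y)\prod_{i\ge0}\frac{a^c(f^iy)}{a^c(f^ix)}.
\]
By Lemma~\ref{Lsmooth} these covectors are uniformly smooth in $y$, and $f^*\omega_{fx}=a^c(x)\omega_x$. Put $S_i=\omega_{f^ix}(V_i)$ and
\[
e_i=S_{i+1}\circ f-a^c(f^ix)S_i.
\]
Applying \eqref{fchord} to the point $f(y+V_i(y))$ gives $e_i=O(v_i^{2-2\d})$. All derivatives of $e_i$ are uniformly bounded, so interpolation gives $\|e_i\|_{C^1}\le Cv_i^{3/2}$. Also $S_0(x)=O(v_0^{3/2})$ by \eqref{fomega}.

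Express $S_0$ in terms of $e_0,\dots,e_{n-1}$ and $S_n$, and subtract its value at $x$. Since $f^i$ contracts the stable segment, we obtain
\begin{equation}\label{fs}
s\le C\sum_{i=0}^np_iv_i^{3/2},\qquad p_i=\frac{\|Df^i|_{E^s_x}\|}{J_i(x)}.
\end{equation}
The same computation with $\omega^u$, without subtracting the value at $x$, bounds the other component of $V_0$. Thus
\begin{equation}\label{fv}
v_0\le C\sum_{i=0}^n(p_i+q_i)v_i^{3/2},\qquad q_i=\|Df^i|_{E^u_x}\|^{-1}.
\end{equation}

\emph{Step 2: summing over pieces.} Let $A_n<\infty$ be the supremum of $\sum v_0$ over all families of nonoverlapping $n$-pieces in an unstable segment $I$ of length one. For a given $i\le n$, cut $f^iI$ into segments of length between $1/4$ and $1/2$. Group the pieces according to the segment that contains the image of their initial point.

By bounded distortion, $p_i$ and $q_i$ are constant on each group up to a bounded factor. The sum of $q_i$ over the groups is $O(1)$, since $I$ has length one. The sum of $\|Df^i|_{E^s}\|$ over the groups is also $O(1)$. Indeed, the groups give Bowen balls of length $i$ with bounded overlap, and the images of these balls under $f^i$ have volume comparable to $\|Df^i|_{E^s}\|$ by the volume lemma \cite{Bo}. As the center expands uniformly, the sum of $p_i$ over the groups is $O(\theta^i)$, after increasing $\theta<1$ if necessary.

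The images of the pieces of one group are $(n-i)$-pieces in a segment of length one. Summing \eqref{fv} therefore gives
\[
A_n\le C\sum_{j=0}^n\theta^{j/2}A_j.
\]
For large $n$ the term $j=n$ can be absorbed on the left. The discrete Gronwall inequality then shows that $A_n$ is bounded. Summing \eqref{fs} now gives
\begin{equation}\label{fsum}
\sum_{\text{pieces}}\big(s+v_0^{3/2}\big)\le C\sum_{i=0}^n\theta^i\theta^{(n-i)/2}\longrightarrow0.
\end{equation}

\emph{Step 3.} Let $x'\in W^u_\loc(x)$ and $y\in W^s_\loc(x)$ be close to $x$. Cut $[x,x']$ into $n$-pieces with endpoints $x_j$. Let $y_j$ be the point where $W^s_\loc(x_j)$ meets the two-dimensional local unstable manifold of $y$.

On the tangent plane of that manifold, the kernel of $\omega$ is $E^u$. By \eqref{fchord}, the distance from $y_{j+1}$ to $W^u_\loc(y_j)$ is $O(s+v_0^{3/2})$ for the corresponding piece. The foliation $W^u$ is Lipschitz inside the manifold \cite[\S4]{LY1}, so these errors add up to a bounded multiple of \eqref{fsum}. The last of the points $y_j$ does not depend on $n$. It therefore lies in $W^s_\loc(x')\cap W^u_\loc(y)$.
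\end{proof}

\subsection{Proof of Theorem C and its corollary}

\begin{proof}[Proof of Theorem C]
Suppose that the formula fails. By Lemma~\ref{Lclose}, the strong foliations are jointly integrable. The map $f$ is topologically conjugate to its linear part $A$. Gan and Shi \cite[Theorem 5.1]{GS} proved that joint integrability has two consequences: the conjugacy takes $W^u$ to the strong unstable foliation of $A$, and every periodic orbit of $f$ has the same center exponent as $A$.

By Liv\v sic's theorem, $\mu$ has that center exponent too. The conjugacy preserves entropy. It also preserves unstable entropy, since it takes increasing subordinate generators to increasing subordinate generators. So the image of $\mu$ violates the entropy formula for $A$.

A hyperbolic matrix in ${\rm GL}_3(\Z)$ is totally irreducible, because a reducible characteristic polynomial would have a root $\pm1$. This contradicts Corollary~A.1.
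\end{proof}

\begin{proof}[Proof of Corollary C.1]
The SRB measure has full dimension along the unstable leaves of the Anosov splitting. Its entropy is the sum of its positive exponents. If $\chi_2>0$, the formula follows from \cite{LY2,BPS}.

If $\chi_2<0$, the entropy is $\chi_1$. Apply Theorem~C to $f^{-1}$. The entropy along the strong stable foliation of $f$ is then $h^s=\max\{0,\chi_1+\chi_2\}$. By \cite{LY2,BPS},
\[
\dim\mu_{\rm SRB}=1+\frac{\chi_1-h^s}{|\chi_2|}+\frac{h^s}{|\chi_3|},
\]
which is the stated formula.
\end{proof}

\end{document}
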